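\documentclass[11pt,a4paper]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\git}{\mathbin{/\mkern-6mu/}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\sO}{\mathscr O}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sS}{\mathscr S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
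\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\bI}{\mathbf I}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bS}{\mathbf S}
\newcommand{\bs}{\mathbf s}
\newcommand{\bd}{\mathbf d}
\newcommand{\R}{\mathrm R}
\newcommand{\LL}{\mathrm L}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Env}{Env}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

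\title[Duality for singular multiplicative Hitchin fibres]{Langlands duality for singular fibres of twisted multiplicative Hitchin fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gallego proved that certain pairs of (twisted) multiplicative Hitchin fibrations have dual generic fibres. We extend this duality to singular fibres, in all Dynkin types. The Poincar\'e bundle extends to a maximal Cohen--Macaulay sheaf, and this sheaf gives an equivalence of derived categories over all elliptic points of the base which avoid, at the poles, the singularities of the cameral cover of the monoid. The cameral curve may be reducible and singular, the acting group may have any isogeny type, and no ampleness is assumed. An example shows that the condition at the poles cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Multiplicative Hitchin fibrations}
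Fix a smooth connected projective curve $C$ over $\C$. Let $G$ be a simply-connected semisimple group of rank $r$ with a pinning and maximal torus $T$. Let $\theta$ be a diagram automorphism, possibly trivial, with $\ell$ orbits on the Dynkin diagram. Twisted conjugation $g*x=gx\theta(g)^{-1}$ extends to the Vinberg monoid $M=\Env(G)$ and commutes with its central torus $Z$. It factors through $G/K$ for any subgroup $K\subset Z_G^\theta$ of the $\theta$-fixed part of the centre. The quotient is
\[
\fc=M\git G=\bbA^\ell\times\bbA^r,
\]
where $\bbA^r$ is the abelianization of $M$.

A \emph{pole datum} is a map $D:C\to[\bbA^r/Z]$. Let $\cM$ be the stack of lifts of $D$ to $[M/(G/K\times Z)]$, and let $\cA$ be the affine space of lifts of $D$ to $[\fc/Z]$. The \emph{(twisted) multiplicative Hitchin fibration} is the map $\cM\to\cA$; see \cite{HM,Wang,Gallego}. Every very flat monoid is a pullback of $M$, so nothing is lost by working with $M$. A point of $\cM$ is \emph{regular} if all its values have stabilizers of dimension $\ell$.

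\subsection{Langlands duality}\label{sec:pairs}
Let $G_\theta$ be the coinvariant group of \cite[Section 4]{Gallego}. It is simply-connected, with maximal torus $T_\theta=T/(1-\theta)T$. Following Gallego, but allowing any $K$, we consider a second group $\check G$ acting on a monoid $\check M$ with the same quotient $\fc$.
\begin{enumerate}
\item[(I)] Suppose that $G$ is simply-laced and that no $\theta$-orbit contains two adjacent nodes. Then $\check G=(G^\theta/K)^\vee$, whose simply-connected cover is $G_\theta$. It acts by conjugation on $\check M=\Env(G_\theta)\times_{\bbA^\ell}\bbA^r$, where $\bbA^r\to\bbA^\ell$ multiplies the coordinates in each orbit.
\item[(II)] Suppose that $G=\SL_{2\ell+1}$ and $\theta\neq\id$, so that $K=1$. Then $(\check G,\check M)=(G,M)$, and the map to $\fc$ is composed with the involution $a_i\mapsto(-1)^ia_i$ of $\bbA^\ell$. This involution plays the role of the automorphism of order $4$ in \cite{Gallego}.
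\end{enumerate}
We also allow products of these. The pole datum defines a second fibration $\check\cM\to\cA$, and we call $(\cM,\check\cM)$ a \emph{dual pair}. Every semisimple group occurs as $\check G$.

Gallego's main results \cite[Theorems 1.1--1.3]{Gallego} concern sufficiently ample pole data, with $\theta=\id$ or $K=1$. They say that the generic fibres of a dual pair are dual Beilinson $1$-motives. This gives a derived equivalence over the locus $\cA^\sharp$ where the cameral curve is smooth and unramified over the poles \cite[Corollary 1.4]{Gallego}. The classical limit of a conjecture of Elliott and Pestun \cite{EP}, \cite[Appendix A]{Gallego} asks for an equivalence that includes the singular fibres.

\subsection{Duality for singular fibres}
Let $W$ be the $\theta$-fixed subgroup of the Weyl group and put $\Lambda=X_*(T^\theta/K)$. The quotient $\fc$ has a cameral cover $\tilde\fc\to\fc=\tilde\fc/W$, where $\tilde\fc$ is a toric variety. Let $\fc^\circ\subset\fc$ be the open set over which $\tilde\fc$ is smooth. It contains the image of the unit group and the complement of the discriminant. Each $a\in\cA$ has a cameral curve $\tilde C_a\to C$, obtained by pullback. We define open sets
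\[
\cA^{\el}\subset\cA^\circ\subset\cA.
\]
A point $a$ lies in $\cA^\circ$ if $\tilde C_a\to C$ is generically \'etale and $a$ takes values in $[\fc^\circ/Z]$. The second requirement concerns only the values of $a$ at the poles. The point lies in $\cA^{\el}$ if it is moreover \emph{elliptic}, meaning that the stabilizer in $W$ of an irreducible component of $\tilde C_a$ fixes no non-zero element of $\Lambda$. Thus $\cA^{\el}$ contains the generic points treated in \cite{Gallego}, but its cameral curves may be reducible, and their singularities away from the poles are unrestricted.

We write $D^b$ for the bounded derived category of coherent sheaves, and MCM for maximal Cohen--Macaulay. Our main result is proved in section \ref{sec:mainproof}.

\begin{thm}\label{thm:main}
Let $(\cM,\check\cM)$ be a dual pair with an arbitrary pole datum. Over $\cA^\circ$ both fibrations are flat, with reduced local complete intersection fibres. Over $\cA^{\el}$ they are proper and Deligne--Mumford.

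Let $S$ be a scheme of finite type over $\cA^\circ$, and choose regular sections $\epsilon$ of $\cM_S$ and $\check\epsilon$ of $\check\cM_S$. There is a canonical Poincar\'e sheaf $\sK$ on $\cM_S\times_S\check\cM_S$, compatible with base change and flat over each factor with MCM fibres of rank one. If $S$ maps to $\cA^{\el}$, then $\sK$ is the kernel of an equivalence
\[
\bS:D^b(\cM_S)\overset{\sim}{\longrightarrow}D^b(\check\cM_S)
\]
with the following properties.
\begin{enumerate}
\item \emph{(Normalization).} $\bS(\epsilon_*\sO_S)=\sO_{\check\cM_S}$.
\item \emph{(Hecke compatibility).} For $\lambda\in\Lambda$ and a section $\tilde c$ of the smooth locus of the cameral curve, $\bS$ turns the abelian Hecke translation attached to $(\lambda,\tilde c)$ into the tensor product with the Wilson line bundle $\sL_{\lambda,\tilde c}$.
\end{enumerate}
Regular sections exist \'etale locally on $\cA^\circ$. In particular $D^b(\cM_a)\cong D^b(\check\cM_a)$ for every $a\in\cA^{\el}(\C)$. If in addition $\tilde C_a$ is smooth, these two fibres are dual Beilinson $1$-motives.
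\end{thm}

When the global Steinberg sections of \cite[Sections 3.7 and 5.2]{Gallego} are available, one can take $S=\cA^{\el}$.

\subsection{The condition at the poles}
One would like to have the equivalence at every elliptic point of $\cA$. This is false, as we show in section \ref{sec:example}.

\begin{thm}\label{thm:sharp}
There is a dual pair of type \emph{(I)}, with $K=1$, which has elliptic points outside $\cA^\circ$, and such that $D^b(\cM_a)$ and $D^b(\check\cM_a)$ are inequivalent at every one of them.
\end{thm}

For that pair, Theorem \ref{thm:main} finds exactly the elliptic fibres which are derived equivalent. We do not claim that $\cA^{\el}$ is maximal for every pair. At the non-elliptic points of $\cA^\circ$ we construct the kernel but prove no equivalence.

\subsection{Earlier work}
For ordinary Hitchin fibrations, duality for smooth cameral curves is due to Donagi and Pantev \cite{DP}, and to Chen and Zhu \cite{CZ} in positive characteristic. Dhillon, Fedorov and Pantev \cite{DFP} have proved a local version, again for smooth cameral covers. The model for Theorem \ref{thm:main} is Arinkin's autoduality of compactified Jacobians of integral planar curves \cite{Ar1,Ar2}. That theorem has been extended to reduced curves, to $\SL_n$ and $\PGL_n$, and beyond the elliptic locus in type $\mathsf A$; see \cite{MRV,GS,Toda}. These results rest on spectral curves and on Haiman's theorem on isospectral Hilbert schemes. They also apply to those multiplicative fibres of type $\mathsf A$ which are described by a planar spectral curve. A partial transform for more general integrable systems was constructed by Arinkin and Fedorov \cite{AF}.

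\subsection{Strategy of the proofs}
Over $\fc^\circ$, the two quotient stacks of a dual pair are \'etale locally modelled on $[\fh/H]$ and $[\fh^\vee/H^\vee]$, for Langlands dual groups which vary from point to point. We therefore work with abstract cameral data, in the spirit of Donagi and Gaitsgory \cite{DG}. Their deformations are unobstructed, which is why no ampleness is needed.

The main step is to show that the reflexive extension of the Poincar\'e bundle is MCM. This is clear at regular points. Any other point is joined to a regular one by a chain of elementary modifications of Iwahori structures, and we propagate the MCM property along such chains. Here we use the parahoric Hitchin stacks of Yun \cite{Yun}, reflection functors of the kind used by Bezrukavnikov and Mirkovi\'c \cite{BM}, and the equivariant geometric Satake equivalence \cite{BF,YZ}. The passage from this property to the equivalence follows Arinkin's method of estimating supports.

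\subsection{Contents of the paper}
Section \ref{sec:cameral} introduces cameral data and their Hitchin fibres. Section \ref{sec:abelian} constructs the Poincar\'e bundle, section \ref{sec:sheaf} extends it, and section \ref{sec:FM} proves the equivalence. Section \ref{sec:mult} applies this to multiplicative fibrations, and section \ref{sec:example} contains the counterexample. Appendix \ref{app:springer} proves two lemmas on Grothendieck--Springer maps.

An open subset is called \emph{big} if its complement has codimension at least $2$. We write $f^{[*]}F$ for the reflexive hull of $f^*F$.

\section{Cameral data and their Hitchin fibres}\label{sec:cameral}

\subsection{Cameral data}
In sections \ref{sec:cameral}--\ref{sec:FM}, $A$ is any torus of rank $\ell$, with cocharacter lattice $\Lambda$ and Lie algebra $\fa$, and $W\subset\Aut(\Lambda)$ is any finite group. We identify $\fa$ with $\Lie A^\vee$ by a $W$-invariant positive definite integral form.

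Let $H$ be a connected reductive group with maximal torus $A$ and Weyl group $W_H\subset W$. We recall some facts from \cite{Kostant}, \cite{DG} and \cite[Sections 2.1--2.4]{Ngo}. The map $\chi:\fh\to\fc_H=\fa/W_H$ is flat. The irregular locus has codimension at least $3$ in $\fh$ and at least $2$ in each fibre. The stack $[\fh^{\reg}/H]$ is a gerbe over $\fc_H$, neutralized by the Kostant section. Its band $J_H$ consists of the $W_H$-equivariant maps $f$ from the cover $\fa$ to $A$ such that $\alpha(f(\xi))=1$ whenever $\alpha$ is a root and $s_\alpha\xi=\xi$. It maps to the centralizer group scheme over all of $\fh$. The gradients $q_1,\dots,q_\ell$ of the components of $\chi$ are a basis, over $\C[\fc_H]$, of the $H$-equivariant maps $\fh\to\fh$. They restrict to a basis of the $W_H$-equivariant maps $\fa\to\fa$.

\begin{defn}
A \emph{cameral datum} on a scheme $U$ is a finite flat cover $\pi:\tilde U\to U$ with a $W$-action, together with an open subgroup $J\subset\pi_*(\tilde U\times A)^W$. We require that \'etale locally $(\tilde U,J)$ is the pullback of $(W\times^{W_H}\fa,J_H)$ by a map $a:U\to\fc_H$, for some $H$ as above.
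\end{defn}

We call such a presentation a \emph{chart}. It is given by $H$, an open and closed subset $\tilde U'\subset\tilde U$, and a $W_H$-equivariant map $\gamma:\tilde U'\to\fa$. We put $\fh_a=U\times_{\fc_H}\fh$.

Given $\tilde u\in\tilde U$, we can conjugate by $W$ and replace $H$ by the centralizer of $\gamma(\tilde u)$, so that $W_H$ is the stabilizer $W_{\tilde u}$. By Luna's slice theorem this does not change $[\fh_a/H]$ \'etale locally. The root datum of the resulting group $H_{\tilde u}$ is independent of the chart. Indeed, its centre is the image of $J$ under evaluation at $\tilde u$. This determines the root lattice, and the roots are the primitive vectors of that lattice which are negated by a reflection in $W_{\tilde u}$. Replacing every $H$ by $H^\vee$ therefore gives a well-defined \emph{dual datum} $(\tilde U,\check J)$ for the torus $A^\vee$.

\begin{defn}
A \emph{Hitchin stack} for a cameral datum is a stack $\cX\to U$ with an open substack $\cX^{\reg}$ which is a $J$-gerbe, such that \'etale locally there are a chart and an isomorphism $\cX\cong[\fh_a/H]$ respecting regular loci and bands.
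\end{defn}

\begin{lemma}\label{lem:rigid}
An isomorphism of $J$-gerbes between the regular loci of two Hitchin stacks extends uniquely to the Hitchin stacks. Hence every cameral datum has a canonical Hitchin stack $\cX$ with $\cX^{\reg}=BJ$, on which $BJ$ acts.
\end{lemma}

\begin{proof}
Hitchin stacks have affine diagonal, and their structure sheaves have depth at least $2$ along the irregular locus. This gives uniqueness, so existence is a local question. Automorphisms of a $J$-gerbe are locally trivial, so it suffices to compare the stacks of two charts $\gamma,\gamma'$ with the same $H$ and $\tilde U'$.

Write $\gamma'=\sum f_iq_i(\gamma)$ with $f_i\in\sO(U)$. The formula
\begin{equation}\label{eq:change}
\varphi\longmapsto\sum f_iq_i(\varphi)
\end{equation}
defines an equivariant map $\fh_a\to\fh$. Invariant functions and equivariant maps on $\fh_a$ are determined by their restrictions to $\tilde U'$. So the map lands in $\fh_{a'}$, and exchanging the charts gives its inverse. It preserves each Borel subalgebra, and therefore respects the bands. The local actions of $BJ$ glue by uniqueness.
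\end{proof}

\subsection{The universal Hitchin fibration}
Let $\cB$ be the stack of cameral data on $C$ whose cover $\tilde C\to C$ is generically \'etale. Let $h:\cH\to\cB$ be the stack of sections of the canonical Hitchin stack. It contains the Picard stack $\cP=\Bun_J$ as an open substack, and $\cP$ acts on it. The stack $\cP$ is smooth over $\cB$ of relative dimension $d=h^1(\fj)-h^0(\fj)$, where $\fj=\Lie J=(\pi_*\sO\otimes\fa)^W$. The dual datum gives $\check\cP\subset\check\cH$ over the same base.

\begin{prop}\label{prop:smooth}
The stacks $\cB$ and $\cH$ are algebraic and smooth over $\C$.
\end{prop}

\begin{proof}
Suppose that the cover underlying a cameral datum is put in a family. Then each chart extends \'etale locally. Namely, $\tilde U'$ extends by Hensel's lemma, $\gamma$ extends because taking invariants is exact, and $\tilde U'\to U\times_{\fc_H}\fa$ remains an isomorphism by Nakayama's lemma. The groups $H_{\tilde u}$ at nearby points are forced. Thus $\cB$ is representable and \'etale over the algebraic stack of finite flat covers of $C$ with $W$-action. By \cite{HR}, the Weil restriction of a stack of finite type with affine diagonal along a flat projective map is algebraic, locally of finite type and has affine diagonal. This applies to $\cH\to\cB$.

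We now lift a point along a square-zero extension of Artin rings. Cover $C$ by finitely many henselian discs, including those at the branch points, and by the affine complement of their centres. On the affine curve the \'etale cover lifts uniquely, and $J$-torsors lift. On a disc, a point of $\cB$ is given by a map $a$ to $\fc_H$, and a point of $\cH$ by a map $\varphi$ to $\fh$, with $a=\chi(\varphi)$. We may lift $a$, respectively $\varphi$, arbitrarily. The gluing isomorphisms on the punctured discs lift because the cover is \'etale there and $J$ is smooth.
\end{proof}

The function field of $C$ and its henselizations are $C_1$ fields, so tori over them have no higher cohomology. It follows that
\begin{equation}\label{eq:tsen}
H^2(C,N)=0\quad\text{for every abelian \'etale sheaf $N$ which is generically a torus.}
\end{equation}
The norm $\pi_*(\tilde C\times A)\to J$ is surjective on Lie algebras. Its cokernel has finite support and its kernel is generically a torus. Hence
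\[
\Nm:\Bun_A(\tilde C)\longrightarrow\cP
\]
is smooth and surjective.

\subsection{Parahoric structures}\label{sec:parahoric}
Let $B$ be a scheme smooth over $\cB$, and let $U\to C\times B$ be an \'etale map with a chart. Choose a function on $C$ which is \'etale on the image of $U$. Subtracting its value at $c$ gives a coordinate $z$ at $c$, for every point of $U$ over $(c,b)$.

Let $\bI\subset H[[z]]$ be the standard Iwahori subgroup, and let $\bQ\supset\bI$ be a parahoric subgroup with reductive quotient $L$. Modify $\cX_b$ at $c$ by replacing $H$ and $\fh$ with the Bruhat--Tits group scheme of $\bQ$ and its Lie algebra. The sections of the modified stack form an algebraic stack $\cH^{\bQ}\to U$, with a residue map to $[\fl/L]$. We have $\cH^{H[[z]]}=U\times_\cB\cH$. The map $\cH^{\bI}\to\cH^{\bQ}$ is the pullback of the Grothendieck--Springer map of $L$.

\begin{lemma}\label{lem:residue}
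Around any point of $C\times\cB$ one can choose $B$, $U$ and the chart so that all the residue maps $\cH^{\bQ}\to[\fl/L]$ are smooth.
\end{lemma}

\begin{proof}
Start from any choice. Replace $B$ by $B\times\bbA^\ell$, with new coordinates $\varepsilon_i$, and replace $\gamma$ by $\gamma+\sum\varepsilon_iq_i(\gamma)$ on the open set where this is still a chart.

Take a point of $\cH^{\bQ}$ over an Artin ring, and a lift of its residue along a square-zero extension. Lift $\varphi\in\Lie\bQ$ with this residue and glue as in Proposition \ref{prop:smooth}. The deformed cameral datum comes from a lift of the point of $U$. On the disc at $c$ we now have two charts, the fixed one and the one defined by $\varphi$, which agree modulo the square-zero ideal. By adjusting the lifts of the $\varepsilon_i$ we make them agree modulo $z$.

The change of chart \eqref{eq:change} then adds to $\varphi$ a combination of the elements $zq_i(\varphi)$. The $q_i$ preserve $\Lie\bQ$, because it is the intersection of $\fh((z))$ with a conjugate of some $\fh[[z^{1/m}]]$. So the residue is unchanged.
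\end{proof}

We always make such a choice. Taking $\bQ=H[[z]]$, we see that $\cP$ is big in $\cH$ and that $U\to\fc_H$ is smooth. Thus $\tilde U$ is smooth, and by generic smoothness the generic cameral curves over $\cB$ are smooth.

\subsection{The fibres}
For $b\in\cB(\C)$, define $\fj^\flat\supset\fj$ in the same way as $\fj$, using the normalization of $\tilde C_b$. Let $\delta(b)=\sum_c\delta_c$ be the length of $\fj^\flat/\fj$. We call $b$ \emph{elliptic} if there is no non-zero $W$-equivariant map from the set of irreducible components of $\tilde C_b$ to $\Lambda$. Equivalently, $H^0(\fj^\flat)=0$. Monodromy groups are constructible in families and can only shrink under specialization, so the elliptic points form an open substack $\cB^{\el}$.

\begin{prop}\label{prop:fibres}
The map $h$ is flat. Its fibres are reduced local complete intersections in which $\cP_b$ is dense, and $\cH_b=\cP_b$ if $\tilde C_b$ is smooth. Over $\cB^{\el}$, the map $h$ is proper and Deligne--Mumford.
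\end{prop}

\begin{proof}
At a branch point $c$, with completed local ring $\sO_c$ and fraction field $F_c$, let $X_c$ be the reduced affine Springer fibre of the Kostant section. Its regular locus is $P_c=J(F_c)/J(\sO_c)$. By \cite{KL} and \cite[Sections 3.4, 3.7 and 3.8]{Ngo}, we have
\[
\dim(X_c\setminus P_c)<\dim P_c=\delta_c,
\]
and $X_c$ is covered by the $P_c$-translates of a projective variety. Every $J$-torsor on a punctured disc is trivial. So gluing gives a surjection $\cP_b\times\prod X_c\to\cH_b$ whose fibres are the orbits of $\prod P_c$. Therefore $\dim(\cH_b\setminus\cP_b)<d$, and all points of $\cH_b$ are regular at $c$ if $\delta_c=0$. Since $\cH$ is smooth and $\cP$ is dense in it, miracle flatness gives the first two sentences.

For properness we work over a scheme $B$ smooth over $\cB^{\el}$, and first check the valuative criterion. Let $R$ be a discrete valuation ring over $B$ with fraction field $E$, and let $\eta$ be the generic point of the special fibre of $C_R$. Near $\eta$ we have $\cX=BJ$, and $J$ is a torus. A section over $C_E$ becomes generically trivial after a finite extension of $E$, and then it extends over $\eta$. Now take two sections over $C_R$ and an isomorphism between them over $C_E$. Its orders along the components of the special cameral curve form an equivariant map to $\Lambda$. They vanish by ellipticity, so the isomorphism extends over $\eta$. In both cases finitely many closed points of the regular surface $C_R$ remain. Across these, $H$-torsors, their isomorphisms and their Higgs fields extend uniquely. In particular the diagonal is finite.

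It remains to prove quasi-compactness. The group $\pi_0(\cP_b)$ is a quotient of $\pi_0(\Bun_A(\tilde C_b))_W$, which is finite by ellipticity. So $\cH_b$ is quasi-compact, by the surjection above. Let $\cH'$ be a quasi-compact open neighbourhood of it. By the valuative criterion, $\cH'=\cH$ over the local ring of $B$ at $b$. Hence $\cH'$ is proper over a neighbourhood of $b$. There it is closed in $\cH$, and dense by flatness, so it equals $\cH$.
\end{proof}

The next statement is the analogue of Ng\^o's $\delta$-regularity.

\begin{prop}\label{prop:delta}
If $B$ is a scheme smooth over $\cB^{\el}$, then the closure of $\{\delta\geq k\}$ has codimension at least $k$ in $B$.
\end{prop}

\begin{proof}
Fix $b$. The connected commutative group with Lie algebra $\fj^\flat(\sO_c)$ acts on each irreducible component of $X_c$, so it has a fixed point. Glue these fixed points to a point $x\in\cH_b$, with local Higgs fields $\varphi_c$. The centralizer of $\varphi_c$ in $\fh(\sO_c)$ contains $\fj^\flat(\sO_c)$, while the $q_i(\varphi_c)$ span $\fj(\sO_c)$. These vectors are the rows of $d\chi_{\varphi_c}:\fh(\sO_c)\to\sO_c^\ell$. So $\coker d\chi_{\varphi_c}$ has length at least $\delta_c$.

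A tangent vector to $B$ deforms the maps $a$ of the charts. This gives a linear map
\[
T_bB\longrightarrow\bigoplus_c\coker d\chi_{\varphi_c},
\]
which by \eqref{eq:change} depends only on the deformation of the cameral datum. It is surjective, since $a$ can be deformed arbitrarily, and it vanishes on the image of $dh_x$. Thus $dh_x$ has corank at least $\delta(b)$. In characteristic zero, the locus where the corank is at least $k$ has image of codimension at least $k$.
\end{proof}

\section{Abelian duality}\label{sec:abelian}

The duality of this section is that of \cite{DP,CZ}. We give a proof because our covers have arbitrary monodromy, and because we need an explicit description at the ramification points.

A $\check J$-torsor $y$ induces a $W$-equivariant $A^\vee$-bundle $\tilde y$ on $\tilde C$. For an $A$-bundle $E$ on $\tilde C$, let $\langle E,\tilde y\rangle$ be the Deligne pairing \cite{Deligne}. It is bimultiplicative and defined in families. For $\lambda\in\Lambda$ and a smooth point $\tilde c$ over $c$, we have $\langle\sO(\lambda\tilde c),\tilde y\rangle=\lambda(\tilde y)_{\tilde c}$. Put $\sS_{\lambda,\tilde c}=\Nm\sO(\lambda\tilde c)$. This $J$-torsor is trivialized away from $c$.

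\begin{prop}\label{prop:pairing}
Let $B$ be a scheme smooth over $\cB$, or a geometric point of $\cB$ with smooth cameral curve. Then $\langle E,\tilde y\rangle$ descends canonically along $\Nm$ to a bimultiplicative line bundle $\bP$ on $\cP\times_B\check\cP$. In particular
\begin{equation}\label{eq:AJ}
\bP(\sS_{\lambda,\tilde c},y)=\lambda(\tilde y)_{\tilde c}.
\end{equation}
Over a geometric generic point $b$ of $B$ the following hold.
\begin{enumerate}
\item The isomorphism $\sS_{w\lambda,w\tilde c}=\sS_{\lambda,\tilde c}$ corresponds to the equivariant structure of $\tilde y$.
\item If $\alpha$ is a root of $H_{\tilde c}$ and $\lambda\in\Z\alpha^\vee$, the trivialization of $\sS_{\lambda,\tilde c}$ extends over $c$. It corresponds to the trivialization of $\lambda(\tilde y)_{\tilde c}$ defined by any point of the fibre $y_c$.
\item If $b$ is elliptic, $\bP$ makes $\cP_b$ and $\check\cP_b$ dual Beilinson $1$-motives.
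\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be the kernel of $\Nm$. It is smooth over $B$, and classifies pairs $(E,\tau)$ where $\tau$ trivializes $\Nm E$. We need a bimultiplicative trivialization of $\langle E,\tilde y\rangle$ on $N\times_B\check\cP$.

We first work over an algebraically closed field, with $\tilde C$ smooth. Stabilizers of points are then cyclic Weyl groups, so they have order at most $2$. At a ramification point with root $\alpha$, choose a uniformizer $\zeta$ with $s_\alpha\zeta=-\zeta$. The norm of $\zeta^\mu$ is $\zeta^{\mu+s_\alpha\mu}(-1)^{s_\alpha\mu}$. It lies in $J(\sO_c)$ exactly when $s_\alpha\mu=-\mu$ and $\langle\alpha,\mu\rangle$ is even, that is, when $\mu\in\Z\alpha^\vee$.

The group of rational maps from $\tilde C$ to $\Gm$ is a cohomologically trivial $W$-module, by Hilbert's Theorem 90 and Tsen's theorem. Hence so is its tensor product with $\Lambda$. It follows that $E$ has a rational section $f$ with norm $\tau$, unique up to products of functions $w(g)/g$. Write its divisor as $\sum\mu_{\tilde c}\tilde c$, so that
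\[
\langle E,\tilde y\rangle=\bigotimes_{\tilde c}\mu_{\tilde c}(\tilde y)_{\tilde c}.
\]
We trivialize this line by choosing a point of $y_c$ for each $c$.

To see that these choices do not matter, move the $\mu_{\tilde c}$ above $c$ to a single point by elements of $W$, and let $\mu$ be their sum. Since $\tau$ is a trivialization, $\mu=0$ if $c$ is unramified and $\mu\in\Z\alpha^\vee$ otherwise. In both cases $\mu$ is trivial on $\check J_c$, as required.

The choice of $f$ does not matter either. For a divisor $wD'-D'$ our trivialization is the equivariance isomorphism $\langle\sO(wD'),\tilde y\rangle\cong\langle\sO(D'),\tilde y\rangle$. This is natural in $\sO(D')$, so for $D'=\operatorname{div}g$ it is the tautological one. We have obtained a bimultiplicative trivialization $t$, compatible with isomorphisms and with embeddings of fields.

The power $t^{|W|}$ is the trivialization induced by $\tau$ through
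\[
\langle E,\tilde y\rangle^{|W|}\cong\Big\langle\bigotimes_wwE,\tilde y\Big\rangle,
\]
and this makes sense on all of $N\times_B\check\cP$. Its $|W|$-th roots form a finite \'etale cover. By Galois invariance, $t$ is a section of this cover at the generic points of any smooth atlas, and by normality it extends to a global section. The extension is bimultiplicative. It agrees with $t$ over $b$, because after extending scalars every point is a product of generic ones in each variable. This defines $\bP$, and (1) and (2) hold by construction.

In (3), both Picard stacks are proper and Deligne--Mumford of dimension $d$, so they are Beilinson $1$-motives. Consider the map from $\check\cP_b$ to the dual of $\cP_b$. An object of its kernel is a torsor $y$ with a multiplicative trivialization of $\bP(-,y)$. By \eqref{eq:AJ} this gives a section of $\tilde y$. The section is $W$-invariant by (1), and comes from a section of $y$ by (2). It determines the trivialization, because the $\sS_{\lambda,\tilde c}$ generate $\cP_b$. So the kernel is trivial as a groupoid.

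The map is therefore bijective on automorphisms and injective on isomorphism classes. In particular it is an isomorphism on the abelian varieties, and $|H^0(\check J)|=|\pi_0(\cP_b)|$. Exchanging the two data gives $|H^0(J)|=|\pi_0(\check\cP_b)|$, so it is also bijective on components.
\end{proof}

\section{The Poincar\'e sheaf}\label{sec:sheaf}

\subsection{Definition}
The construction of $\bP$ is canonical, so it descends to $\cP\times_\cB\check\cP$. By Proposition \ref{prop:fibres}, this is a big smooth open substack of the local complete intersection $\cH\times_\cB\check\cH$, which is therefore normal. Let $\sK$ be the reflexive extension of $\bP$. It is invertible on the smooth open substacks $\cP\times_\cB\check\cH$ and $\cH\times_\cB\check\cP$. The isomorphism
\begin{equation}\label{eq:equiv}
\sK(gx,y)\cong\sK(g,y)\otimes\sK(x,y),\qquad g\in\cP,
\end{equation}
extends from the regular loci by reflexivity, and likewise in the second variable.

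\begin{thm}\label{thm:MCM}
The sheaf $\sK$ is MCM. Consequently $\sK$ and its dual $\sK^\vee$ are flat over $\cH$ and over $\check\cH$, with MCM fibres.
\end{thm}

\subsection{Bott--Samelson sheaves}
Choose $U$ and a chart as in Lemma \ref{lem:residue}. For a simple reflection $s$ of the affine Weyl group of $H$, let $\bQ_s$ be the corresponding minimal parahoric subgroup. Put
\[
Y=\cH^{\bI}\times_\cB\check\cH,\qquad Y_s=\cH^{\bQ_s}\times_\cB\check\cH,\qquad Y_H=U\times_\cB\cH\times_\cB\check\cH,
\]
with projections $p_s:Y\to Y_s$ and $p:Y\to Y_H$.

Each $\cH^{\bQ}$ is smooth. The locus where the marked point is unramified is dense in it and flat over $\cB$. So the three stacks above are local complete intersections, and the locus $y\in\check\cP$ is smooth and big in each. In particular they are normal. The maps $p_s$ and $p$ are flat pullbacks of Grothendieck--Springer maps. They are finite and flat on a big open subset of $Y$, so their direct images preserve reflexive sheaves.

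For words $\bs$ in the simple affine reflections, define reflexive sheaves on $Y$ by
\[
E_\emptyset=p^{[*]}\sK,\qquad E_{s\bs}=p_s^{[*]}p_{s*}E_{\bs}.
\]

\begin{prop}\label{prop:BS}
For every word $\bs$ the following hold.
\begin{enumerate}
\item Each $p_{s*}E_{\bs}$ is locally free on the locus $y\in\check\cP$.
\item There is a vector bundle $\mathscr V$ on $Y$ such that $p^{[*]}p_*E_{\bs}\cong E_\emptyset\otimes\mathscr V$.
\end{enumerate}
\end{prop}

\begin{proof}
Restrict to $y\in\check\cP$, and pass to the $\check J$-torsor of points of $y_c$, where $c$ is the marked point. Denote the resulting smooth stacks by $\hat Y$, $\hat Y_s$ and $\hat Y_H$.

We claim that the line bundle $E_\emptyset$ descends from $\hat Y$ to $\hat Y_s$. A big open subset of $Y$ consists of triples $(\tilde c,x,y)$, where $\tilde c\in\tilde U'$ is a smooth point of its cameral curve and $x,y$ are regular. Shrink it to a big open subset which is a flat double cover of an open subset of $Y_s$. Write $s=z^\lambda s_\alpha$, with $\lambda\in\Z\alpha^\vee$. The covering involution is
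\[
\sigma(\tilde c,x,y)=(s_\alpha\tilde c,\ x\otimes\sS_{\lambda,\tilde c},\ y),
\]
where we choose the sign in $z^\lambda$ to match $\sO(\lambda\tilde c)$. Indeed, where $c$ is unramified the Iwahori structures compatible with the Higgs field are the chambers of one apartment, and the formula is clear. It holds everywhere because the space of modifications at $c$ is separated.

The chosen point of $y_c$ trivializes $\lambda(\tilde y)_{\tilde c}$. So \eqref{eq:AJ} gives an isomorphism $\sigma^*E_\emptyset\cong E_\emptyset$. By Proposition \ref{prop:pairing}(1) it is an involution. By Proposition \ref{prop:pairing}(2) it is the identity on the fixed divisor, whose generic points lie over generic points of $\cB$. Thus $E_\emptyset$ descends to a line bundle on a big open subset of $\hat Y_s$. Since $\hat Y_s$ is smooth, the claim follows.

Let $R=\C[\fa]$, on which affine reflections act through their linear parts. We have $p_{s*}\sO=\sO\otimes_{R^s}R$ and $p_*\sO=\sO\otimes_{R^{W_H}}R$. By the claim and the projection formula, each $E_{\bs}$ is a direct sum of copies of $E_\emptyset$ on $\hat Y$, and (1) follows. More precisely, for $\bs=(s_1,\dots,s_n)$ we obtain on $\hat Y$ an isomorphism
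\[
p^*p_*E_{\bs}\cong E_\emptyset\otimes_RN_{\bs},\qquad
N_{\bs}=R\otimes_{R^{W_H}}R\otimes_{R^{s_1}}R\otimes\cdots\otimes_{R^{s_n}}R.
\]

Over the regular part of $\fa$, the module $N_{\bs}$ is a sum of lines, indexed by an element of $W_H$ and a subword of $\bs$. Give a line degree $\mu$ if the product of the element and the subword lies in $z^\mu W_H$. The corresponding summand of $p^*p_*E_{\bs}$ is $\bP(x\otimes\sS_{\mu,\tilde c},y)$, and we have identified it with $\bP(x,y)$ by means of the point of $y_c$. So the descent datum from $\hat Y$ to $Y$ is generically the action of $\check J$ on $N_{\bs}$ which is given in degree $\mu$ by the character $\mu$ of $A^\vee$.

Now $N_{\bs}$ is the $A$-equivariant cohomology of the smooth projective variety
\[
H[[z]]\times^{\bI}\bQ_{s_1}\times^{\bI}\cdots\times^{\bI}\bQ_{s_n}/\bI.
\]
The lines correspond to its $A$-fixed points, and their degrees record the images of these points in the affine Grassmannian. By the decomposition theorem, $N_{\bs}$ is, up to shifts, the equivariant cohomology of the Satake sheaf of a representation $V$ of $H^\vee$.

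By \cite[Lemma 2.2 and Section 5]{YZ}, this cohomology is $V\otimes R$, and the equivariant Chern class of the determinant line bundle acts at $\xi\in\fa$ as $e+\xi$. Here $e$ is a regular nilpotent element, a sum of simple root vectors. (We apply the cited result to each simple factor and rescale the class to match our form. The two sign conventions for $z^\mu$ differ by the Chevalley involution, which only changes $V$ and $e$.) By localization, this class acts in degree $\mu$ by the scalar $(\mu,\xi)$. So for generic $\xi$, the part of degree $\mu$ is the $\mu$-weight space of the centralizer of $e+\xi$.

The descent datum is therefore the action on $V$ of $\check J$, embedded in $H^\vee$ as the centralizer of $e+\gamma$. The section $e+\gamma$ is conjugate over $\tilde U'$ to the Kostant section. Hence (2) holds on the locus $y\in\check\cP$, with $\mathscr V$ the bundle associated with $V$ and with the fibre at $c$ of the $H^\vee$-bundle of $y$. This bundle is defined on all of $Y$, and the isomorphism extends by reflexivity.
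\end{proof}

\subsection{Proof of Theorem \ref{thm:MCM}}
We show that $\sK$ is MCM at a $\C$-point $(x,y)$, by induction on the number of points of $C$ where $x$ is irregular. If there are none, $\sK$ is invertible at $(x,y)$. Otherwise let $c$ be such a point. Choose a chart around $c$, let $u\in U$ be the corresponding point, and let $\varphi\in\fh[[z]]$ be the local Higgs field of $x$.

Let $\mathrm{Fl}_\varphi$ be the set of $g\bI$ in the neutral component of the affine flag variety such that $\varphi\in\Ad(g)\Lie\bI$. Each of its elements defines a point of $Y$, by modifying $x$ at $c$ and keeping $u$ and $y$. We need two properties of this set.

First, some element of $\mathrm{Fl}_\varphi$ gives a modification $x'$ which is regular at $c$. Indeed, $\varphi$ is conjugate under $H((z))$ to the Kostant section. The conjugating element can be moved to the neutral component because $J(F_c)\to\pi_1(H)$ is surjective, as one sees by taking norms of cocharacters from a splitting field.

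Second, a minimal gallery joining two chambers of $\mathrm{Fl}_\varphi$ lies in $\mathrm{Fl}_\varphi$. Indeed, in an apartment containing both chambers, an affine root which is positive on both is positive along the gallery. Consecutive chambers define points in the same fibre of some $p_s$.

Call a $\C$-point of $Y$ \emph{good} if all the $E_{\bs}$ are MCM there. By induction, $\sK$ is MCM at $(x',y)$. The map $p$ is finite and flat over a neighbourhood of $(u,x',y)$. By Proposition \ref{prop:BS}(2), $p^*p_*E_{\bs}$ is MCM above this point. Hence so are $p_*E_{\bs}$ and $E_{\bs}$. Thus $\mathrm{Fl}_\varphi$ contains a good point.

The locus in $Y_s$ over which $p_s$ is not finite is pulled back from $\cH^{\bQ_s}$, so its generic points have $y\in\check\cP$. By Proposition \ref{prop:BS}(1), Lemma \ref{lem:rankone} applies to every $E_{\bs}$. It shows that a fibre of $p_s$ which contains a good point consists of good points. It also shows that
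\begin{equation}\label{eq:derived}
\LL p_s^*\R p_{s*}E_{\bs}=E_{s\bs}
\end{equation}
along that fibre. So all points of $\mathrm{Fl}_\varphi$ are good. In particular the fibre of $p$ over $(u,x,y)$ consists of good points.

Put $F=\R p_*E_\emptyset$ and work near $(u,x,y)$. By \eqref{eq:derived} and Lemma \ref{lem:summand}, $\LL p^*F$ is a direct summand of some $E_{\bs}$, so it is an MCM sheaf. As $p$ has finite Tor-dimension and the stacks are Gorenstein, the complex $\LL p^*\R\mathcal{H}om(F,\sO)=\R\mathcal{H}om(\LL p^*F,\sO)$ is also a sheaf. Since $p$ is surjective, Nakayama's lemma shows that neither $F$ nor $\R\mathcal{H}om(F,\sO)$ has cohomology in positive degrees. So $F$ is an MCM sheaf. The trace splits $\sK\to p_*E_\emptyset$ on a big open subset, and hence everywhere. Therefore $\sK$ is MCM at $(x,y)$.

The dual of an MCM sheaf on a Gorenstein stack is MCM. The last assertion of the theorem follows from miracle flatness, since $\cH$ and $\check\cH$ are smooth. \qed

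\section{The Fourier--Mukai transform}\label{sec:FM}

In this section $B$ is a connected affine scheme smooth over $\cB^{\el}$, and all stacks are pulled back to $B$. Thus $\cH$ and $\check\cH$ are smooth Deligne--Mumford stacks of dimension $n=\dim B+d$, proper over $B$. Since $\cP$ is big in $\cH$, we have $\omega_{\cH/B}=h^*(\det\Lie\cP)^{-1}$. We shrink $B$ so that this bundle is trivial. For $y\in\check\cH_b$, let $\sK_y$ be the corresponding sheaf on $\cH_b$.

\subsection{Estimates for supports}

\begin{lemma}\label{lem:support}
Fix $y\in\check\cH_b$. An irreducible family $Q\subset\check\cH_b$ of points $y'$ with $\Ext^*_{\cH_b}(\sK_y,\sK_{y'})\neq0$ has dimension at most $\delta(b)$. The same holds with the two arguments of $\Ext$ exchanged.
\end{lemma}

\begin{proof}
Let $V$ be a non-zero $\Ext$ group; it is finite-dimensional. Translating both sheaves by $\cP_b$ and using \eqref{eq:equiv}, we get $V\otimes\sO\cong V\otimes\sK_y^{-1}\otimes\sK_{y'}$ on $\cP_b$. Taking determinants shows that $\sK_y^{-1}\otimes\sK_{y'}$ is torsion on $\cP_b$.

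So if $y'$ and $gy'$ both lie in $Q$, with $g\in\check\cP_b$, then $\bP(-,g)$ is torsion. By \eqref{eq:AJ}, $\tilde g$ is torsion on the smooth locus of $\tilde C_b$. Its pullback to the normalization therefore lies in a fixed countable set. The differential of this pullback map has the same kernel as $H^1(\fj)\to H^1(\fj^\flat)$, of dimension $\delta(b)$. Hence the fibres of the action map $\check\cP_b\times Q\to\check\cH_b$ have dimension at most $\delta(b)$, and $d+\dim Q\leq d+\delta(b)$.
\end{proof}

\begin{lemma}\label{lem:finite}
Up to isomorphism, only finitely many $g\in\check\cP_b$ satisfy $H^0(\cH_b,\sK_g)\neq0$.
\end{lemma}

\begin{proof}
The line bundle $\sK_g$ is numerically trivial, because $\pi_0(\check\cP_b)$ is finite. As $\cH_b$ is reduced and proper, a non-zero section trivializes $\sK_g$ on a connected component. By \eqref{eq:equiv}, $\sK_g$ is then trivial on every component. So the points in question form a closed subgroup, and it suffices to show that the Kodaira--Spencer map $\kappa_b:\Lie\check\cP_b\to H^1(\cH_b,\sO)$ is injective.

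Our invariant form, multiplied by $|W|$, defines a homomorphism $J\to\check J$ which is bijective on Lie algebras. It induces an \'etale homomorphism $\phi:\cP\to\check\cP$. The composite
\[
\det\Lie\cP\xrightarrow{\ \wedge^d(\kappa\circ d\phi)\ }\R^dh_*\sO\xrightarrow{\ \text{trace}\ }\det\Lie\cP
\]
is a function $f$ on $B$, whose formation commutes with base change.

The geometric generic fibre of $h$ is a finite union of translates of a gerbe over an abelian variety $P$. The pairing $\bP(x,\phi x')$ defines an isogeny from $P$ to its dual, by Proposition \ref{prop:pairing}(3). This isogeny is symmetric, because $\bP(x,\phi x')^{|W|}=\langle\tilde x,\phi\tilde x'\rangle$ is symmetric. So a multiple of it is the isogeny attached to a non-degenerate line bundle $N$, whose differential is contraction with $c_1(N)\in H^1(P,\Omega^1)$. Hence $f$ is a non-zero rational multiple of the non-zero integer $c_1(N)^d$. Thus $f$ is a non-zero constant, and every $\kappa_b$ is injective.
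\end{proof}

\subsection{The equivalence}
We use Grothendieck duality for proper Deligne--Mumford stacks, and the identification of $B$-linear functors with kernels \cite{BFN}.

\begin{thm}\label{thm:FM}
For every scheme $S$ of finite type with a map to $\cB^{\el}$, the pullback of $\sK$ is the kernel of an equivalence $D^b(\cH_S)\to D^b(\check\cH_S)$.
\end{thm}

\begin{proof}
We first work over $B$, with the functor $\Phi:D^b(\check\cH)\to D^b(\cH)$ defined by $\sK$. Its left adjoint $\Phi^L$ has kernel $\sK^\vee[d]$. Let $\Psi$ be the kernel of $\Phi^L\Phi$, regarded on $\check\cH\times\check\cH$, and let $\Psi\to\Delta_*\sO$ be the counit. Over the generic point of $B$, the functor $\Phi$ is the Fourier--Mukai transform of dual Beilinson $1$-motives. So it is an equivalence there \cite[Appendix A]{CZ}.

The derived fibre of $\Psi$ at $(y,y')$ is dual to $\R\Hom_{\cH}(\sK_y,\sK_{y'})$, which lies in degrees $[0,n]$. This complex vanishes unless $y$ and $y'$ lie over the same $b$ and $\Ext^*_{\cH_b}(\sK_y,\sK_{y'})\neq0$. By Proposition \ref{prop:delta}, $B$ is a finite union of strata on each of which $\delta$ is at most the codimension. So by Lemma \ref{lem:support} the support of $\Psi$ has dimension at most $n$. Moreover, the part of it where $y$ or $y'$ is irregular has dimension less than $n$.

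Locally $\Psi$ is a complex of free modules in degrees $[-n,0]$, on a smooth stack of dimension $2n$. By the acyclicity lemma, $\Psi$ is a Cohen--Macaulay sheaf of pure dimension $n$. In particular its support is the locus where $\Hom(\sK_y,\sK_{y'})\neq0$. Every component of the support meets $\check\cP\times\check\cP$, where it is quasi-finite over the first factor by Lemma \ref{lem:finite}. So every component dominates $B$, and the counit is injective.

We next show that the counit is surjective over each $y\in\check\cP$. The sheaf $y_*\C$ is a sum of simple sheaves indexed by the characters of $\Aut(y)=H^0(\check J)$. The counit is surjective on such a summand as soon as $\Phi$ does not kill it, that is, as soon as the character occurs in $\sK_y$. By \eqref{eq:AJ}, all products of the characters $g\mapsto\lambda(g(\tilde c))$ occur. These characters separate the elements of $H^0(\check J)$, so they generate its character group.

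The cokernel of the counit therefore has codimension at least $n+2$. Its projective dimension is at most $n+1$, since $\Psi$ and $\Delta_*\sO$ are Cohen--Macaulay of codimension $n$. So it is zero, and $\Phi$ is fully faithful.

As $\omega_{\cH/B}$ is trivial, $\R\Hom(F,F')$ and $\R\Hom(F',F)[d]$ are dual perfect complexes on $B$. So the left and right orthogonals of the image of $\Phi$ coincide, and $D^b(\cH)$ is the direct sum of the image and its orthogonal. Objects of the orthogonal vanish over the generic point of $B$. Hence every torsion-free coherent sheaf lies in the image. Let $v$ be an \'etale cover of $\cH$ by an affine scheme. Then $v_*\sO$ is a filtered union of torsion-free coherent sheaves. For $F$ in the orthogonal we get $\R\Hom(v^*F,\sO)=0$, so $F=0$. Thus $\Phi$ is an equivalence.

We have shown that $\sK$ and $\sK^\vee\otimes\omega_{\cH/\cB}[d]$ are inverse under convolution, through the unit and counit. This is a smooth-local statement on $\cB^{\el}$. By flatness it is preserved by any base change. Both kernels are flat over both factors, so they preserve bounded coherent complexes in either direction.
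\end{proof}

\section{Twisted multiplicative Hitchin fibrations}\label{sec:mult}

We return to the notation of the introduction and put $A=T^\theta/K$. Products of Hitchin stacks are Hitchin stacks, so it suffices to treat pairs of types (I) and (II).

\subsection{The cameral cover}
Let $T_+$ be the maximal torus of the unit group of $M$ and let $\bar T$ be its closure. For $b\in\bbA^r$ and $\beta=\sum n_j\alpha_j$, put $b^\beta=\prod b_j^{n_j}$. Let $\bd(b)\in\bar T$ be the element which acts by $b^{\omega-\mu}$ on the $\mu$-weight space of the irreducible representation of highest weight $\omega$. Then $(t,b)\mapsto t\,\bd(b)$ identifies $T\times\Gm^r$ with $T_+$. By \cite{Vinberg}, $\bar T$ is the normal toric variety whose cone is generated by the Weyl conjugates of the $r$ coordinate cocharacters $\bd_j$ of $\bd$.

Twisted conjugation by $T$ is translation by $(1-\theta)T\cong T/T^\theta$. We set $\tilde\fc=\bar T\git T$, a normal toric variety with torus $T_\theta\times\Gm^r$. The twisted Chevalley isomorphism \cite[Section 4]{XZ}, \cite[Section 4.2]{Gallego} says that $\fc=\tilde\fc/W$. The coordinates on $\fc$ are the $b_j$ and the twisted traces $a_i$ in the representations whose highest weights $\varpi_i$ are the orbit sums of fundamental weights. By Jantzen's twining formula \cite{Jantzen},
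\begin{equation}\label{eq:traces}
a_i(t\,\bd(b))=\sum_{\mu\in X^*(T_\theta)}m_i(\mu)\,\mu(t)\,b^{\varpi_i-\mu},
\end{equation}
where the $m_i(\mu)$ are the weight multiplicities of the fundamental representations of $G_\theta$.

In case (I), the same formula describes the map to $\fc$ from the maximal torus of $\check M$. Both cameral covers are the normalization of $\fc$ in $T_\theta\times\Gm^r$, so they coincide. In case (II) we have $G_\theta=\mathrm{Sp}_{2\ell}$. By \eqref{eq:traces}, translation by $-1\in T_\theta$ multiplies $a_i$ by $(-1)^i$. So this translation identifies the two covers.

\begin{lemma}\label{lem:toric}
Let $\tilde u$ be a smooth point of $\tilde\fc$. Near $\tilde u$, the map $\bar T\to\tilde\fc$ is a torsor under $T/T^\theta$, and $M$ is smooth at the points of $\bar T$ above $\tilde u$. In case (I), $\check M$ is smooth at $\tilde u\in\tilde\fc\subset\check M$.
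\end{lemma}

\begin{proof}
Let $\bar\tau$ be the smooth face corresponding to the orbit of $\tilde u$, and let $\tau$ be its preimage in the cone of $\bar T$. The invariant function $\prod b_j$ has order $1$ along every generator $w\bd_j$. So the images of the generators of $\tau$ are exactly the primitive generators of $\bar\tau$.

Distinct generators of $\tau$ have distinct images. Indeed, the image of $w\bd_j$ determines $j$. Since it spans an extremal ray, $w\omega_j^\vee$ projects to a vertex of the image of its Weyl polytope in the $\theta$-coinvariants. So $w\omega_j^\vee$ maximizes on this polytope all the $\theta$-invariant linear forms in an open set. A general such form is regular, and has a unique maximum.

Thus $\tau$ is generated by part of a basis which maps to part of a basis. This proves the first assertion.

A point above $\tilde u$ is a unit times the idempotent $e$ of $\tau$. By \cite[Theorem 2.2.1 and Corollary 2.2.5]{Brion}, $M$ is smooth at $e$ if the monoid $M_e=\{m:me=em=e\}$ is smooth, and $M_e$ is normal with connected reductive unit group. The closure of its maximal torus is the affine space defined by the generators $v_i$ of $\tau$.

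Its Weyl group permutes the $v_i$, so each reflection $s_\alpha$ exchanges two of them. The relation $v_i-v_j=\langle\alpha,v_i\rangle\alpha^\vee$ forces $\alpha^\vee=\pm(v_i-v_j)$. So the unit group is a product of groups $\GL_m$. A normal reductive monoid is determined by its unit group and its torus closure \cite{Vinberg}. Hence $M_e$ is a product of matrix monoids, and is smooth. The same argument applies to $\check M$.
\end{proof}

\subsection{Local structure}

\begin{prop}\label{prop:local}
Over $\fc^\circ$, the stacks $[M/(G/K)]$ and $[\check M/\check G]$ are Hitchin stacks for cameral data with cover $\tilde\fc$. These structures are $Z$-equivariant.
\end{prop}

\begin{proof}
We treat $[M/G]$. The same argument applies to $\check M$, and dividing by a central subgroup only divides the local groups by it.

Let $x\in\bar T$ lie over a smooth point $\tilde u$. It is fixed by $T^\theta$, whose centralizer in $G$ is $T$, and its $T$-orbit is closed by Lemma \ref{lem:toric}. By Luna's criterion \cite{Luna2}, its $G$-orbit is closed. So its stabilizer $H$ is reductive. By Lemma \ref{lem:toric} again, $T^\theta$ is its own centralizer in $H$. Hence $T^\theta$ is a maximal torus of $H$, and $N_H(T^\theta)/T^\theta\subset W_{\tilde u}$.

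We claim that $H$ is connected with Weyl group $W_{\tilde u}$. Since $\tilde\fc$ and $\fc$ are smooth at these points, $W_{\tilde u}$ is generated by elements $w\neq1$ which fix pointwise a divisor through $\tilde u$. Such a divisor meets the open torus. Otherwise $w$ would fix a vector of the cocharacter lattice and act trivially on the quotient by it, so it would be unipotent.

Take $x'\in T_+$ over a general point of the divisor. Its stabilizer is the fixed group of the semisimple automorphism $\Ad(x')\theta$, so it is connected \cite[Theorem 8.2]{Steinberg}. The Weyl group of this stabilizer contains $w$, and is cyclic because it fixes the divisor pointwise. So $w=s_\alpha$ for a root $\alpha$ of the stabilizer. The point $x$ is a limit of such points $x'$. By semicontinuity of the $\alpha$-weight space of the Lie algebra of the stabilizer, $\alpha$ is a root of $H^0$. Thus $W_{\tilde u}\subset W_{H^0}$, which proves the claim.

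Let $N$ be the normal space to the orbit at $x$. The $T^\theta$-weights on the tangent space of $M$ are constant along the part of $\bar T$ where $M$ is smooth. So the non-zero ones are those of $\fg$. Hence $N$ has the same non-zero weights as $\fh$, and it is the sum of $[\fh,\fh]$ and a trivial representation. Luna's slice theorem \cite{Luna1} gives an \'etale neighbourhood $U\to\fc$ and isomorphisms
\[
[M/G]\times_\fc U\cong[N/H]\times_{N\git H}U=[\fh_a/H].
\]

The $T^\theta$-fixed locus of the slice is $\tilde U'=U\times_{\fc_H}\fa$. Near $x$ the fixed locus of $M$ is $\bar T$, so after shrinking $U$ we have $\tilde U'\subset\bar T$. The induced map $W\times^{W_H}\tilde U'\to\tilde\fc\times_\fc U$ is finite and birational with normal target, so it is an isomorphism.

Over the generic point of $\fc$, the stabilizers of the points of $\bar T$ identify the band with $\pi_*(\tilde\fc\times T^\theta)^W$. All the charts just constructed respect this identification. So the local groups $J$ glue. The structure is $Z$-equivariant because it is so generically.
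\end{proof}

\begin{prop}\label{prop:dual}
The two cameral data of Proposition \ref{prop:local} are dual.
\end{prop}

\begin{proof}
A root $\alpha$ of $H_{\tilde u}$ and its coroot can be read off at a general point of the divisor through $\tilde u$ fixed by $s_\alpha$. We saw that this divisor meets the torus. So it suffices to compare stabilizers at points $x=t\,\bd(b)\in T_+$.

For a $\theta$-orbit $O$ of roots of $G$, let $\beta_O$ be its sum, and let $\varepsilon_O$ be the scalar by which $\theta^{|O|}$ acts on its root spaces. The automorphism $\Ad(x)\theta$ permutes these root spaces cyclically. So the common restriction to $T^\theta$ of the roots in $O$ is a root of the stabilizer exactly when
\begin{equation}\label{eq:roots}
\beta_O(t)\,b^{-\beta_O}=\varepsilon_O.
\end{equation}

In case (I), every orbit consists of orthogonal roots and $\varepsilon_O=1$ \cite[Section 8]{Steinberg}. The corresponding coroot is $\sum_{\alpha\in O}\alpha^\vee$. Identify the roots of $G$ with its coroots. Then $\Lambda$ becomes the character lattice of $\check G$, and this coroot becomes the root $\beta_O$ of $\check G$. Condition \eqref{eq:roots} says that $\beta_O$ is a root of the centralizer of the corresponding point of $\check M$. So the two stabilizers are dual.

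In case (II), $\Lambda=\Z^\ell$ is identified with its dual by the standard basis $e_i$. The $\theta$-fixed positive roots form a basis $\zeta_i$ of $X^*(T_\theta)$, and $\zeta_i(-1)=-1$. The orbits are as follows.
\[
\begin{array}{c|c|c|c}
\text{restricted root}&\text{coroot}&\beta_O&\varepsilon_O\\ \hline
\pm e_i\pm e_j&\pm e_i\pm e_j&\pm\zeta_i\pm\zeta_j&1\\
\pm e_i&\pm2e_i&\pm\zeta_i&1\\
\pm2e_i&\pm e_i&\pm\zeta_i&-1
\end{array}
\]
Translation by $-1$ preserves \eqref{eq:roots} in the first row, and exchanges the conditions of the last two rows. So it exchanges roots and coroots.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}
Pull back the structures of Propositions \ref{prop:local} and \ref{prop:dual} along $C\times\cA^\circ\to[\fc^\circ/Z]$. We obtain a map $\cA^\circ\to\cB$, under which $\cA^{\el}$ is the preimage of $\cB^{\el}$. The stacks $\cM$ and $\check\cM$ are the stacks of sections of Hitchin stacks for dual data.

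By \eqref{eq:tsen}, the two regular gerbes are trivial on each curve $C\times\{a\}$. Their sections deform without obstruction, since $H^2(C,\fj)=0$. So regular sections exist \'etale locally on $\cA^\circ$. By Lemma \ref{lem:rigid}, regular sections over $S$ identify $\cM_S$ with $\cH_S$ and $\check\cM_S$ with $\check\cH_S$.

The statements on the fibrations, the kernel and the equivalence now follow from Proposition \ref{prop:fibres} and Theorems \ref{thm:MCM} and \ref{thm:FM}. The statement on smooth cameral curves is Proposition \ref{prop:pairing}(3).

The section $\epsilon$ becomes the unit of $\cP$, along which $\sK$ is trivial. This gives (1). For (2), note that every $y$ is regular at the image of a smooth point $\tilde c$. So the Wilson line bundle $\sL_{\lambda,\tilde c}$, with fibres $\lambda(\tilde y)_{\tilde c}$, is defined on all of $\check\cM_S$. It equals $\sK(\sS_{\lambda,\tilde c},-)$, by \eqref{eq:AJ} and reflexivity on the universal family. The abelian Hecke operator is translation by $\sS_{\lambda,\tilde c}$, so (2) follows from \eqref{eq:equiv}. \qed

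\section{An example in low rank}\label{sec:example}

We prove Theorem \ref{thm:sharp}. Let $G=\SL_2\times\SL_2$, let $\theta$ exchange the factors, and let $K=1$. Then $M=\Mat_2\times\Mat_2$, with invariants $a=\tr(x_1x_2)$ and $b_j=\det x_j$. The dual group is $\check G=\PGL_2$, acting on
\[
\check M=\{(x,b_1,b_2)\in\Mat_2\times\bbA^2:\det x=b_1b_2\}.
\]
The cameral cover is $\{uv=b_1b_2\}$, with $a=u+v$. So $\fc^\circ$ is the complement of the origin.

Take $C=\bbP^1$ and the $Z$-torsor $(\sO(1),\sO(1))$. Let $b_1=b_2=b\in H^0(\sO(2))$ have two distinct zeros. Then $\cA=H^0(\sO(2))$. The cameral curve of $a$ is the curve $\Gamma$ of arithmetic genus one given by $u^2-au+b^2=0$ in the total space of $\sO(2)$. The point $a$ is elliptic when $a^2-4b^2$ is not a square. It follows that the elliptic points outside $\cA^\circ$ are the sections $a$ which vanish at exactly one zero $c$ of $b$. Fix such an $a$. Then $\Gamma$ is an integral rational curve with a single singular point, which lies over $c$.

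By the spectral correspondence, $\check\cM_a$ is the stack of rank one torsion-free sheaves on $\Gamma$, modulo the Picard stack of $\bbP^1$. This is the disjoint union of two copies of the compactified Jacobian of $\Gamma$, which is isomorphic to $\Gamma$. The Grothendieck group of coherent sheaves on $\Gamma$ is generated by the structure sheaf and a point. So $K_0(D^b(\check\cM_a))$ has rank at most $4$.

A point of $\cM_a$ consists of two $\SL_2$-bundles and maps $\varphi_2:E_1\to E_2(1)$ and $\varphi_1:E_2\to E_1(1)$, both of determinant $b$, whose composite $\varphi$ has trace $a$. Keeping only $(E_1,\varphi)$ gives a map to the $\SL_2$ Hitchin fibre with spectral curve $\Gamma$, which is a $\mu_2$-gerbe over $\Gamma$. This map is representable and proper. Its fibre parametrizes the subsheaves of $\coker\varphi$ which have length one at each zero of $b$.

At a zero of $b$, the sheaf $\coker\varphi$ has length two, and it is cyclic unless $\varphi$ vanishes there. Such vanishing occurs only at $c$, and only for the unique sheaf on $\Gamma$ of the given degree which is not locally free. So all fibres are single points, except one which is a $\bbP^1$. The reduced stack of $\cM_a$ is therefore a $\mu_2$-gerbe over a proper curve with two irreducible components.

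The generic ranks of the two $\mu_2$-isotypic parts of a sheaf, on the two components, give a homomorphism $K_0(D^b(\cM_a))\to\Z^4$. Its image has rank $4$, as one sees from the structure sheaves of the components and the restrictions to them of the tautological bundle $E_1|_c$. The class of a point with trivial $\mu_2$-action lies in the kernel, and it has infinite order because its Euler characteristic is $1$. So $K_0(D^b(\cM_a))$ has rank at least $5$, and the two derived categories are not equivalent. \qed

\appendix
\section{Reflexive sheaves and Grothendieck--Springer maps}\label{app:springer}

Let $X$ be a normal Gorenstein stack with a flat map to $[\fh/H]$, where $H$ is connected reductive. Let $p:Y\to X$ be the pullback of the Grothendieck--Springer map $\tilde\fh\to\fh$, and assume that $Y$ is normal. The relative dualizing sheaf of $p$ is trivial. If $F$ is reflexive on a normal Gorenstein scheme, then local duality gives
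\begin{equation}\label{eq:ext}
\operatorname{codim}\operatorname{supp}\mathcal{E}xt^i(F,\sO)\geq i+2\qquad(i\geq1).
\end{equation}

\subsection{Semisimple rank one}
Suppose that $H$ has semisimple rank one. Then $Y$ is a divisor of relative degree two in a $\bbP^1$-bundle over $X$. Let $\Sigma\subset X$ be the locus, of pure codimension $3$, over which the fibre is the whole line.

\begin{lemma}\label{lem:rankone}
Let $E$ be a reflexive sheaf on $Y$ such that $F=p_*E$ is MCM at the generic points of $\Sigma$. Suppose that $E$ and $p^{[*]}F$ are MCM at a point $y$, and put $x=p(y)$. Then $F$ is MCM at $x$, the sheaf $E$ is MCM along $p^{-1}(x)$, and $\LL p^*\R p_*E=p^{[*]}F$ along $p^{-1}(x)$.
\end{lemma}

\begin{proof}
If $x\notin\Sigma$, then $p$ is finite and flat near $x$ and the statement is clear. So assume that $X$ is a local scheme with closed point $x\in\Sigma$, and that $Y\subset\bbP^1_X$ has equation $q$. The sheaf $F$ is reflexive, so $q$ is a non-zero-divisor on its pullback to $\bbP^1_X$. Hence $\LL p^*F=p^*F$. For $\eta\in Y$ over $\xi\in X$ we also get
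\begin{equation}\label{eq:depth}
\dim\sO_{Y,\eta}-\depth(p^*F)_\eta=\dim\sO_{X,\xi}-\depth F_\xi.
\end{equation}

Call $\xi\in\Sigma$ \emph{bad} if $\depth F_\xi=2$. By \eqref{eq:depth}, $p^*F$ satisfies the condition $S_2$ except at the generic points of the lines over bad points. Suppose that there is a bad point. Choose one, $\xi$, which has no bad proper generization, and let $\eta$ be the generic point of its fibre. By hypothesis $\xi$ has codimension at least $4$, so $\eta$ has codimension at least $3$. The sheaf $p^*F$ is reflexive on the punctured spectrum at $\eta$, so
\[
H^2_\eta(p^{[*]}F)=H^2_\eta(p^*F).
\]
This group contains the cokernel of $q$ on $H^2_\xi(F)\otimes\sO_{\bbP^1_X,\eta}$. The module $H^2_\xi(F)$ is non-zero, and it has finite length by \eqref{eq:ext}. Since $q$ vanishes at $\eta$, the cokernel is non-zero. So $p^{[*]}F$ is not MCM at $\eta$. But the closure of $\eta$ contains all of $p^{-1}(x)$, and in particular $y$, a contradiction.

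Thus there are no bad points, and $p^*F=p^{[*]}F$. By \eqref{eq:depth} at $y$, the sheaf $F$ is MCM.

The locus where $E$ is not MCM is closed and misses $y$, so it is finite over $X$. It contains the supports of the sheaves $\mathcal E^i=\mathcal{E}xt^i(E,\sO_Y)$ for $i\geq1$. Put $Q=\R^1p_*E$. Grothendieck duality gives
\[
\R p_*\R\mathcal{H}om(E,\sO_Y)=\R\mathcal{H}om(\R p_*E,\sO_X).
\]
Since $F$ is MCM and the fibres of $p$ have dimension at most one, we obtain maps
\[
\mathcal{E}xt^{i+1}(Q,\sO_X)\longrightarrow p_*\mathcal E^i
\]
which are bijective for $i\geq2$ and surjective for $i=1$.

Suppose that $Q\neq0$, and let $m\geq3$ be the codimension of its support. Then the support of $\mathcal{E}xt^m(Q,\sO_X)$ has codimension exactly $m$. That of $p_*\mathcal E^{m-1}$ has codimension at least $m+1$, by \eqref{eq:ext}. This is a contradiction, so $Q=0$. Hence $p_*\mathcal E^i=0$ for $i\geq1$. As the supports are finite over $X$, we get $\mathcal E^i=0$, so $E$ is MCM.
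\end{proof}

\subsection{The longest element}
Now let $H$ be arbitrary. For a simple reflection $s\in W_H$, let $p_s:Y\to Y_s$ be the pullback of the partial Grothendieck--Springer map $\tilde\fh\to\tilde\fh_s$. The next lemma is a coherent form of a familiar property of Soergel bimodules.

\begin{lemma}\label{lem:summand}
Let $s_1\cdots s_N$ be a reduced expression of the longest element $w_0\in W_H$. For $E\in D^b(Y)$, the complex $\LL p^*\R p_*E$ is a direct summand of $\LL p_{s_1}^*\R p_{s_1*}\cdots\LL p_{s_N}^*\R p_{s_N*}E$.
\end{lemma}

\begin{proof}
The two functors are given by the pullbacks to $X$ of the correspondences
\[
\mathrm{St}=\tilde\fh\times_\fh\tilde\fh,\qquad
\mathcal Z=\tilde\fh\times_{\tilde\fh_{s_1}}\tilde\fh\times\cdots\times_{\tilde\fh_{s_N}}\tilde\fh.
\]
Here the fibre products are derived. The first is an ordinary scheme, since it has the expected dimension. Let $\rho:\mathcal Z\to\mathrm{St}$ be the projection to the outer factors. It suffices to split $\sO_{\mathrm{St}}\to\R\rho_*\sO_{\mathcal Z}$.

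Let $\Gm$ act by dilation on $\fh$. The relative dualizing sheaves of $p_s$ and $p$ are trivial, and the Jacobians of these maps are $\alpha_s$ and $\prod_{\alpha>0}\alpha$, of weights $1$ and $N$. So the dualizing complexes of $\mathcal Z$ and $\mathrm{St}$ over the first factor are both trivial, with the same weight. Hence $\rho^!\sO_{\mathrm{St}}\cong\sO_{\mathcal Z}$, equivariantly for $H\times\Gm$.

The unit followed by the trace,
\[
\sO_{\mathrm{St}}\longrightarrow\R\rho_*\sO_{\mathcal Z}\longrightarrow\sO_{\mathrm{St}},
\]
is therefore a $\Gm$-invariant function on $\mathrm{St}$. Its value is constant, because $\Gm$ contracts $\mathrm{St}$ to a product of two flag varieties. Over the regular semisimple locus, the components of $\mathrm{St}$ are indexed by $W_H$, and those of $\mathcal Z$ by subwords. Only the whole word has product $w_0$, so $\rho$ is an isomorphism over the component of $w_0$. Hence the constant is non-zero.
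\end{proof}

\end{document}
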